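\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Memory-Constrained Path Finding in Directed Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A memory-constrained algorithm cannot modify its input and has only a few
writable words of $O(\log n)$ bits. We show how to decide whether a directed
planar graph with $n$ vertices has a path between two given vertices, and how
to report such a path, in deterministic polynomial time with $O(\log n)$ words
of work-space. Thus, directed planar reachability lies in $\mathsf{SC}^2$.
The best published polynomial-time algorithms need about $\sqrt n$ words.
The same bounds follow for monotone paths in polygons with holes and for the
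discrete Fr\'echet distance.
\end{abstract}

\section{Introduction}

A device that searches a large map may be able to read all of it and yet be
unable to store even one mark per junction. It must then do without
breadth-first and depth-first search. In a simple polygon this obstacle can
be overcome, because the dual graph of a triangulation is a tree. Asano
et~al.~\cite{ABB,AMRW} find triangulations and shortest paths there with a
constant number of words.

The situation changes once the map has both cycles and one-way passages, as
when we look for a monotone path in a polygon with holes. We then face the
\emph{directed planar reachability} problem: given a directed planar graph
$G$ with $n$ vertices and two vertices $p$ and $q$, is there a path from $p$
to $q$? One could so far solve it with $O(\log n)$ words in superpolynomial
time, or in polynomial time with polynomially many words.

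In this paper, we achieve polynomial time and $O(\log n)$ words
simultaneously. We generalize planar graphs to \emph{networks}, whose edges
carry monotone maps. In a network, a short face can be eliminated if its
boundary is a directed cycle or consists of two directed paths
(Section~\ref{sec:face}). Euler's formula then shows that every network has
linearly many places where it can be simplified (Section~\ref{sec:net}).

Hence $O(\log n)$ rounds of simplification leave a network of constant size.
None of the intermediate networks is stored. A question about one of them is
answered by a constant number of questions about its predecessor. This gives
our main result, Theorem~\ref{thm:main}, and its geometric consequences
(Section~\ref{sec:alg}). The degree of the polynomial is very large, and we
do not try to reduce it.

\paragraph{Model Assumptions.}
The graph $G$ is a read-only list of edges. It may contain directed cycles,
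and no embedding needs to be supplied. A word has $O(\log n)$ bits, and the
recursion stack counts as work-space. Results go to a write-only stream.
The class $\mathsf{SC}^2$ consists of the decision problems that one
deterministic algorithm solves in polynomial time and $O(\log^2 n)$ bits.
For the geometric applications, we assume that basic predicates on input
points take constant time and space, and that the points have distinct
$x$-coordinates.

\paragraph{Related Work.}
Time-space trade-offs for shortest paths in simple polygons were given by
Asano et~al.~\cite{ABB}, Har-Peled~\cite{HP}, and Oh and Ahn~\cite{OA}.
For undirected graphs, Nisan~\cite{Nisan} placed reachability in
$\mathsf{SC}^2$, and Reingold~\cite{Reingold} reduced the space to
$O(\log n)$ bits. For general directed graphs, Savitch's
algorithm~\cite{Savitch} uses $O(\log^2 n)$ bits and $n^{O(\log n)}$ time,
while Barnes et~al.~\cite{BBRS} obtain polynomial time with
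$n/2^{\Theta(\sqrt{\log n})}$ space.

Planarity helps through separators. Asano and Doerr~\cite{AD} obtained
polynomial time and $O(n^{1/2+\varepsilon})$ space for grid graphs, and Imai
et~al.~\cite{INPVW} did so for all planar graphs. Asano, Kirkpatrick,
Nakagawa, and Watanabe~\cite{AKNW} lowered the space to
$\widetilde O(\sqrt n)$, which is the best published bound that we know of.
Smaller bounds exist for special classes: $O(n^{1/4+\varepsilon})$ for grid
graphs~\cite{JT}, $O(n^{\varepsilon})$ for layered planar graphs~\cite{CT},
and $O(\log n)$ bits for acyclic planar graphs with one source~\cite{ABCDR}.
The problem is also in unambiguous logarithmic space~\cite{BTV}.

Several ingredients of our method have earlier sources. Describing what is
reachable on a directed path by a single position is central to Thorup's
reachability oracle~\cite{Thorup}. Guattery and Miller~\cite{GM} contract
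acyclic planar graphs in parallel by local rules, and they measure progress
by counting changes of direction around vertices and faces. Removing many
independent low-degree features per round goes back to
Kirkpatrick~\cite{Kirkpatrick}, and we select them by pairwise independence,
following Luby~\cite{Luby}. Reingold's algorithm also uses a logarithmic
number of implicit graphs. The new ingredient is a class of networks that is
closed under steps of constant size and always admits many such steps.

\section{Preliminaries}

We first define networks and the ways in which we access and modify them.

\paragraph{Networks.}
A \emph{network} is a plane multigraph of maximum degree $3$, given by the
cyclic order of the edge ends at each vertex. Loops are allowed, and each
component is drawn on its own sphere. The vertices are called \emph{nodes}.
Each edge is a directed \emph{arc} or an undirected \emph{wire}.

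A node $v$ has \emph{levels} $1,\dots,m_v$, and a node together with one of
its levels is a \emph{state}. Each end of a wire is attached to a state of
its node. An arc $a$ from $u$ to $v$ carries a nondecreasing map
\[
 f_a\colon\{0,\dots,m_u\}\to\{0,\dots,m_v\},\qquad f_a(0)=0 .
\]
From a state $(u,x)$ we may \emph{move} down to a lower level of $u$, along
an arc $a$ to $(v,f_a(x))$ if $f_a(x)>0$, or along a wire attached to $(u,x)$
to the state at its other end. Thus a node stands for a directed path that
runs from its top level to its bottom level.

There are two \emph{terminals} $p$ and $q$. They have one level each and are
joined by an arc from $q$ to $p$. A \emph{route} is a sequence of moves from
$p$ to $q$ that repeats no state. Two networks are \emph{equivalent} if both
or neither have a route.

A node of degree $3$ with an incoming and an outgoing arc is a \emph{merge},
a \emph{split}, or a \emph{tap}, according to whether its third edge is an
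incoming arc, an outgoing arc, or a wire. Left and right refer to the
direction of travel. Every network must satisfy four conditions.
\begin{itemize}
\item[(M)] If $a$ is the left and $b$ the right arc into a merge, every
positive value of $f_b$ is at least $\max f_a$.
\item[(S)] If $a$ is the left and $b$ the right arc out of a split, then
$f_b(x)>0$ implies $f_a(x)=\max f_a$.
\item[(T)] The wire of a tap $v$ is attached to level $1$ if it lies on the
left, and to level $m_v$ if it lies on the right.
\item[(O)] All other nodes of degree $3$, and all nodes with two wire ends,
have only one level.
\end{itemize}
Nodes with one level satisfy these conditions automatically.

To \emph{orient} a wire from $(u,x)$ to $(v,y)$ means to replace it by an arc
that maps the levels $x,\dots,m_u$ to $y$ and all others to $0$.

\begin{proposition}\label{prop:basic}
Deleting an edge and orienting a wire preserve the four conditions. If the
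map of an arc is composed, at one end, with a nondecreasing map that
fixes~$0$, the conditions at the other end are preserved.
\end{proposition}
\begin{proof}
Deletion creates no new requirement. For orientation, only taps need to be
checked. A left wire becomes a left incoming arc with values at most $1$, or
a left outgoing arc that is constant on all levels. A right wire becomes a
right incoming arc whose only positive value is $m_v$, or a right outgoing
arc that is positive only at $m_v$. In each case (M) or (S) holds. Finally,
composition at the tail can only shrink the set of values, which preserves
(M). Composition at the head preserves equalities and zeros, and hence~(S).
\end{proof}

\paragraph{Reversal.}
For an arc $a$ from $u$ to $v$, let $f_a^{-1}(y)$ be the least $x$ with
$f_a(x)\ge y$, or $m_u+1$ if there is none. At each node $v$, write
$x^*=m_v+1-x$. The \emph{reverse} of a network has the same drawing, with
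all arcs reversed, each level $x$ renamed $x^*$, the terminals exchanged, and
the maps $f_a^*(y^*)=(f_a^{-1}(y))^*$. Since $f_a(x)\ge y$ if and only if
$f_a^*(y^*)\ge x^*$, this reverses the reachability relation on states.

Reversal exchanges left and right, so (T) is preserved. Condition (M) says
that $f_b^{-1}(y)=f_b^{-1}(1)$ whenever $1\le y\le\max f_a$. This is exactly
(S) for the reversed node. As reversing twice restores the network, (S)
likewise turns into (M). Hence the reverse is an equivalent network.

\paragraph{Queries and Local Steps.}
A \emph{query} asks whether a node exists, for its number of levels, for its
incident edges (with their order, types, other ends, and attachments), or for
a value $f_a(x)$ or $f_a^{-1}(y)$.

Put $D=108$. For a network with $V$ nodes, $E$ edges, $W$ wires among them,
and $c$ components, let
\[
 \Phi=V+E+W+4D\mu,\qquad\text{where } \mu=E-V+c .
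\]
Then $V\le\Phi=O(V)$. A \emph{local step} turns a network into an equivalent
one with smaller $\Phi$. It has a \emph{support}, a connected set of at most
$D$ nodes other than the terminals. It inspects and changes only these nodes
and their incident edges, and it adds at most $D$ nodes. No node that it adds
or changes gets more than twice as many levels as the largest node of the
support. Finally, each query about the changed part must be answerable by
$O(1)$ queries to the old network.

The last requirement holds for the same reason in all our steps. A
\emph{ramp} maps $x<\alpha$ to $0$ and $x\ge\alpha$ to
$\min(\max(x+\beta,\gamma),\delta)$. Ramps express the shifting, removal, and
identification of levels. Every new map will be built from $O(1)$ old maps
and ramps by composition and pointwise maximum, with parameters that are
found by $O(1)$ queries. Its inverse is then also easy to evaluate: the
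inverse of a composition is the composition of the inverses in opposite
order, and the inverse of a maximum is the minimum of the inverses.

\paragraph{The Initial Network.}
With $O(\log n)$ bits, one can find a planar embedding of
$G$~\cite{AM,Reingold} and reduce the problem to an instance in which $p$ and
$q$ lie on a common face~\cite{ABCDR}.\footnote{Cut the sphere along a simple
undirected path from $p$ to $q$, and glue $2n+1$ copies of the resulting disk
side by side. Paths in the new graph project to walks in $G$, and a simple
path from $p$ to $q$ in $G$ lifts to a path that starts in the middle copy.}
In that face we draw a directed path of three edges from the target to the
source. Its two inner vertices become the terminals $q$ and $p$. We replace
every other vertex, of degree $d$, by a path of $d$ nodes joined by wires,
with one node for each incident edge. All nodes have one level, and all arcs
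carry the identity. The resulting network $N_0$ has polynomial size, and it
has a route if and only if $G$ has the desired path. A query to $N_0$ takes
polynomial time and $O(1)$ words.

\section{Reducing a Face}\label{sec:face}

We begin with the two steps that do the main work. A node is \emph{regular}
if it is a merge, a split, a tap, or a node of degree $3$ with at least two
wire ends. The terminals have degree at most $2$ throughout and are not
regular. A face is \emph{clean} if its boundary is a simple cycle of at most
$D$ regular nodes. Each of these nodes has one further edge, its \emph{side
edge}.

A state on the boundary is \emph{open} if we can leave it along the side
edge, possibly after moving down. Any state above an open state is open.
The \emph{run} from a state along a directed path is the sequence of levels
obtained by applying the maps of the path in turn. Once a run has the value
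$0$, it keeps that value. The following is a restatement of (M), (S),
and~(T).

\begin{proposition}\label{prop:side}
Let $a$ and $b$ be arcs on the boundary of a clean face, with $a$ entering
and $b$ leaving a node $v$. If the face lies on their left, then
\begin{itemize}
\item[\textup{(i)}] $f_b(x)=f_b(m_v)$ for every open state $(v,x)$, and
\item[\textup{(ii)}] every move into $v$ along the side edge ends at level
$\max f_a$ or higher.
\end{itemize}
If the face lies on their right, then
\begin{itemize}
\item[\textup{(iii)}] no move into $v$ along the side edge ends above a
positive value of $f_a$.\qed
\end{itemize}
\end{proposition}

\subsection{Cyclic Faces}

A clean face is \emph{cyclic} if all arcs on its boundary $C$ point the same
way around it. The boundary may contain wires, or consist of wires only. By
reversal, we may assume that the face lies on the left of its arcs.

Let $N$ be the network, and let $N'$ be obtained by orienting all wires of
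$C$ so that the face is on their left. These wires are attached to level $1$
at both ends, since each end node has one level or is a tap with its wire on
the left. Runs and open states now refer to $N'$. The \emph{lap} of a node
$z$ of $C$ is the run from $(z,m_z)$ once around $C$, without its starting
state. It assigns a value to each node of $C$, the last one to $z$.

\medskip\noindent
\textbf{Case 1:} \emph{the lap of some node $z$ contains no open state.}
Let $e$ be the edge of $C$ that leaves $z$. We claim that no route in $N$
uses $e$ in the forward direction. After such a move, the route is at or
below the lap. By monotonicity, this stays true under downward moves and
forward moves along $C$. A backward move along a wire other than $e$ ends at
level $1$ of a node that comes earlier in the lap. The lap is positive there,
because it is positive at the next node. A backward move along $e$ would
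repeat a state. Thus the route never reaches an open state and never leaves
$C$, a contradiction.

We therefore delete $e$ from $N$ if it is an arc, and we orient it backward
if it is a wire.

\medskip\noindent
\textbf{Case 2:} \emph{every lap contains an open state.}
By Proposition~\ref{prop:side}(i), a run that meets an open state at $v$
continues as the lap of $v$. A run that starts with a lap and keeps circling
therefore meets open states infinitely often, and so twice at some node $v$.
The lap of $v$ must end in an open state, since by monotonicity no later
return to $v$ is higher than the first. We find such a node $v$ by computing
all laps.

Let $b_w$ be the value of the lap of $v$ at $w$. All $b_w$ are positive, and
by (i) the states $(w,b_w)$ form a closed sequence of moves in $N'$. If a
wire was oriented from $w$ to $w'$, then $b_{w'}=1$, so we can still get from
$(w',1)$ to $(w,1)$ by going around $C$. Hence $N'$ is equivalent to $N$, and
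we continue with $N'$.

Call $z$ an \emph{anchor} if $(z,b_z)$ is open, and let $\theta_z$ be its
lowest open level. By (i), all states in
\[
 Z=\{(z,x): z\text{ is an anchor and }\theta_z\le x\le b_z\}
\]
can reach each other. Let $k\ge1$ be the number of anchors. We make three
changes.
\begin{enumerate}
\item Delete the arc of $C$ that leaves each anchor.
\item At each anchor $z$, remove the levels below $\theta_z$, and identify
the levels $\theta_z,\dots,b_z$ into a new level $1$. Values of an incoming
map in the removed range become $0$. An outgoing side arc treats the new
level $1$ like $b_z$.
\item Inside the face, draw a path of $k$ new nodes with one level each,
joined by wires. Connect them, in order, by wires to level $1$ of the anchors.
\end{enumerate}

The identifications and the new wires only connect states of $Z$, so they
create no new reachability. Conversely, consider a part of an old route that
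enters $C$ by a side edge, follows $C$, and leaves by a side edge. If it uses
no deleted arc, it can meet an anchor only at its last node and only at open
levels, so it survives. Otherwise, it is at or below the levels $b_w$ after
its last deleted arc, by (i). It must then leave from a state of $Z$. By
(ii), it entered $C$ at or above the levels $b_w$. From there we can follow
$C$ to the first anchor, move down to its new level $1$, and take the new
wires to the exit. Thus the new network is equivalent to $N'$.

An anchor that was a tap has $\theta_z=b_z=m_z$ and now has one level. An
anchor that was a split has become a tap with a left wire at level $1$, or a
node of degree $2$ with one wire. Proposition~\ref{prop:basic} covers all
other old nodes. The step preserves connectivity and adds $k$ nodes and
$k-1$ edges, so $\mu$ drops by one. The sum $V+E+W$ grows by less than $4D$.
Hence $\Phi$ decreases.

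\subsection{Lenses}

A clean face is a \emph{lens} if its boundary has no wires and consists of
two directed paths from a node $\sigma$ to a node $\tau$. Then $\sigma$ is a
split and $\tau$ is a merge. Write the left and the right path as
\[
 L=(\sigma=\ell_0,\ell_1,\dots,\ell_g,\tau),\qquad
 R=(\sigma,r_1,\dots,r_h,r_{h+1}=\tau).
\]
The face lies on the right of $L$ and on the left of $R$. The idea is to
replace the two paths by a single one that visits first the nodes $\ell_i$
and then the nodes $r_j$. Before that, we remove useless levels.

\medskip\noindent
\textbf{Trimming the left path.}
Follow the run from $(\sigma,m_\sigma)$ along $L$. As long as it is positive,
no state of $\ell_i$ above the run is reachable from $p$. This follows by
induction on $i$ from Proposition~\ref{prop:side}(iii). If the run drops to
$0$, no route uses the arc at which this first happens. We delete that arc,
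and the step is complete. Otherwise, we remove the levels above the run at
$\ell_1,\dots,\ell_g$.

\medskip\noindent
\textbf{Trimming the right path.}
Follow the run from $(\sigma,m_\sigma)$ along $R$. Suppose that its value at
$\tau$ is $0$. Let $z$ be the last of $r_1,\dots,r_h$ at which it is open, or
$z=\sigma$ if there is none. By (i), a route that takes the arc of $R$ out of
$z$ stays at or below the run. It can then neither leave $R$ nor reach
$\tau$. We delete that arc, and the step is complete.

Otherwise, the top state of every $r_j$ reaches $\tau$ along $R$, and by (i)
so does every open state. A state of $r_j$ whose run does not reach $\tau$
therefore leads to no open state and lies on no route. Such states occupy the
lowest levels of $r_j$. We count them with the inverse maps and remove them,
replacing incoming values in the removed range by $0$.

Both trimmings preserve the four conditions. In particular, the taps on $L$
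keep their bottom level and the taps on $R$ keep their top level.

\medskip\noindent
\textbf{Joining the paths.}
Let $\eta$ be the map of the first arc of $R$, and let $\lambda$ be the map
of the last arc of $L$, both after trimming. Define
\[
 X=\{x:\eta(x)>0\},\qquad Y=\{1,\dots,\max\lambda\}.
\]
Thus $X$ is a top interval of levels of $\sigma$, and $Y$ is a bottom
interval of levels of $\tau$. The trimmings, together with (S) at $\sigma$
and (M) at $\tau$, give two facts.
\begin{itemize}
\item[(A)] From $(\sigma,x)$ with $x\in X$, we can reach every state of
$\ell_1,\dots,\ell_g$.
\item[(B)] From every state of $r_1,\dots,r_h$, we can reach $(\tau,y)$ for
all $y\in Y$.
\end{itemize}

We add a copy of $X$ above the levels of each of $\ell_1,\dots,\ell_g$, and a
copy of $Y$ below the levels of each of $r_1,\dots,r_h$. At $\sigma$ and
$\tau$, the sets $X$ and $Y$ serve as their own copies. We delete the first
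arc of $R$ and the last arc of $L$, and we draw a new arc from $\ell_g$ to
$r_1$ through the face. The maps are as follows.
\begin{itemize}
\item A remaining arc of $L$ maps one copy of $X$ identically to the next.
A remaining arc of $R$ does the same for $Y$. On the other levels, these arcs
act as before.
\item The new arc acts as $\eta$ on the copy of $X$. On the other levels it
acts as $\lambda$, with its positive values in the copy of $Y$.
\item A side arc out of $\ell_i$ treats the copy of $X$ like the former top
level. A side arc out of $r_j$ maps the copy of $Y$ to $0$. Otherwise, side
edges connect the same states as before.
\end{itemize}
These maps are nondecreasing. For the arcs of $R$ and the new arc, this uses
that the old levels of $r_1,\dots,r_h$ have positive images, and that the
positive values of the last arc of $R$ are at least $\max\lambda$.

Every old move can be imitated in the new network. We carry a level of $X$
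from $\sigma$ through its copies before applying $\eta$, and we carry a value
of $\lambda$ through the copies of $Y$ to $\tau$. A move from $X$ along the
first arc of $L$ needs an additional downward move. Conversely, send each
copied state to its original at $\sigma$ or $\tau$. By (A) and (B), every new
move then becomes a possibly empty sequence of old moves. Thus the networks
are equivalent.

It remains to check the conditions. The nodes $\sigma$ and $\tau$ now have
degree $2$. All other nodes keep their type and the side on which their side
edge lies. At a merge $\ell_i$, the new values of the right arc exceed all
old levels. At a split $\ell_i$, the left arc takes its maximum on all new
levels. At a merge $r_j$, the left arc has the same maximum as before. At a
split $r_j$, the right arc vanishes on the new levels. Wires stay at the
bottom of $\ell_i$ and at the top of $r_j$. Proposition~\ref{prop:basic}
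covers the far ends of the side edges. Since $E$ and $\mu$ drop by one,
$\Phi$ decreases. We have shown the following.

\begin{theorem}\label{thm:face}
If a clean face is cyclic or a lens, its nodes are the support of a local
step.\qed
\end{theorem}

\paragraph{Remark.}
An arc of the joined path has to carry two values, one for each side of the
lens. By (A) and (B), one of the two is irrelevant whenever the other is
positive. The numbers of levels therefore add up instead of being multiplied.
This is why a level still fits into $O(1)$ words after $O(\log n)$ rounds.

\section{Reducing a Network}\label{sec:net}

We now show that local steps are plentiful. For this, we need four simpler
kinds of steps.

\medskip\noindent
\textbf{Dead-end step.}
Let $v$ be a nonterminal node with at most one wire end that lacks incoming
arcs or lacks outgoing arcs. If $v$ has no wire, no route visits it, and we
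delete it with its edges. Otherwise, a route cannot both enter and leave $v$
by the wire. We orient the wire away from $v$ if $v$ has no outgoing arc, and
towards $v$ otherwise.

\medskip\noindent
\textbf{Series step.}
Let $v$ be a nonterminal node of degree $2$ with an incoming and an outgoing
arc, or with two wire ends. We remove $v$ and compose the arcs or join the
wires. If its only edge is a loop, we delete the loop with $v$.

\medskip
One of these two steps applies to every irregular node except the terminals.

\medskip\noindent
\textbf{Bridge step.}
Suppose that a face walk of length at most $D$ avoids the terminals and
traverses an edge twice. This edge is a bridge. The terminals are adjacent,
so it does not separate them. A route that crossed it would have to come
back, which is impossible for an arc and repeats a state for a wire. We
delete the edge.

\medskip\noindent
\textbf{Wire step.}
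On the boundary of a clean face, a \emph{stretch} is a maximal nonempty path
of wires between two arcs. It is \emph{reversing} if both arcs point towards
it or both point away from it. By reversal, we may assume that the arcs $a$
and $a'$ enter its end nodes $u$ and $u'$. We handle two situations.

First, suppose that one end, say $u$, is not a tap. Then $u$ has two wires
and one level. We subdivide $a'$ by a node $w$ with the same levels as $u'$,
putting the identity on the arc from $w$ to $u'$. We redraw $a$ through the
face so that it ends at $w$, and we replace its positive value by the level
at which the stretch is attached to $u'$. The states joined by the stretch
can reach each other, so the network stays equivalent. The arc $a$ reaches
$w$ on the side on which the stretch meets $u'$. Hence (M) at $w$ follows
from (T) or (O) at $u'$. We finish with a series step at $u$.

Second, suppose that the stretch is a single wire between two taps. The wire
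lies on the right of one tap, say $u'$, and on the left of the other. By (T),
it joins the top of $u'$ to the bottom of $u$. We stack the levels of $u$ on
those of $u'$, identifying these two states. We replace the taps by a merge
followed by a split, both with these $m_{u'}+m_u-1$ levels and joined by an
identity arc. The four old arcs act on their own parts of the stack. The left
outgoing arc is constant from level $m_{u'}$ upward, and the right one
vanishes below that level. This gives (S). The left incoming arc has values
at most $m_{u'}$, and the positive values of the right one are at least
$m_{u'}$. This gives (M).

In both situations, $W$ drops by one while $V$, $E$, and $\mu$ are unchanged.

\paragraph{Counting the Steps.}
Call a clean face \emph{stuck} if it is neither cyclic nor a lens and admits
no wire step. Going around a face, the direction of the arcs changes an even
number of times. Each change occurs at a reversing stretch or at a
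\emph{cusp}, a corner between two incoming or two outgoing arcs. Give each
stuck face the weight
\[
 (\text{number of changes})+\tfrac14(\text{number of stretches}).
\]
A stuck face has at least two changes. If it has exactly two, it also has a
stretch. Its weight is therefore at least $9/4$.

We claim that the total weight is at most $V$. A cusp of a clean face lies at
a merge or a split, and each such node has exactly one cusp. So the cusps
contribute at most the number of nodes without wires.

Now take a component of the subgraph formed by the wires, with $k$ nodes, of
which $t$ are taps. A stretch has two ends, and a node has at most two
corners between an arc and a wire. Hence the component contains at most $k$
stretches. A reversing stretch of a stuck face has at least two wires and
ends at two taps. There are thus at most $t$ of them, and none if $k\le2$.
Counting wire ends gives $2(k-1)\le t+3(k-t)$, so
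$t\le\lfloor k/2\rfloor+1\le 3k/4$ for $k\ge3$. The component therefore
contributes at most $3k/4+k/4=k$. This proves the claim, and it follows that
at most $4V/9$ faces are stuck.

Let $B$ be the number of irregular nodes. By Euler's formula, there are at
least $E-V\ge V/2-3B/2$ faces. At most $3B$ of them contain an irregular
node, and at most $2E/D\le V/36$ are longer than $D$. Each remaining face is
clean or admits a bridge step, since in degree $3$ a face walk that repeats a
node also repeats an edge. The number of faces that admit a step is thus at
least
\[
 \frac V2-\frac{3B}2-3B-\frac V{36}-\frac{4V}9=\frac V{36}-\frac{9B}2 .
\]
If $B<V/200$, this exceeds $V/200$, and each node lies on at most three
faces. If $B\ge V/200$, at least $V/200-2$ nodes admit a dead-end or series
step. Call a node \emph{active} if it lies in the support of one of our
steps. In both cases, we obtain the following bound.

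\begin{theorem}\label{thm:many}
A network with $V$ nodes has at least $V/600-2$ active nodes.\qed
\end{theorem}

\section{A Memory-Constrained Algorithm for Paths}\label{sec:alg}

We define equivalent networks $N_0,N_1,\dots,N_T$, stopping as soon as at
most $2400$ nodes remain. For each round we store only $O(1)$ words, which
determine where the steps are applied.

\subsection{Preprocessing}

The nodes of $N_i$ have distinct names in $\{1,\dots,U_i\}$, where $U_0$ is
polynomial in $n$ and $U_{i+1}=(D+1)U_i$. A node $v$ that survives a round is
renamed $(v,0)$. The nodes created by a step chosen by $v$ are named
$(v,1),\dots,(v,D)$. We encode these pairs as integers.

Every active node chooses, in some fixed order, one step whose support
contains it. Let $\Delta$ be a constant bound on the number of nodes within
distance $2D+1$ of a node, ignoring directions. Let $P$ be the least prime
above $\max(U_i,4\Delta)$. Given a \emph{seed}
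$(\alpha,\beta)\in\{0,\dots,P-1\}^2$, we \emph{mark} a node $v$ if
\[
 (\alpha v+\beta)\bmod P<\lfloor P/(2\Delta)\rfloor .
\]
An active node is \emph{selected} if it is the only marked node within
distance $2D+1$ of itself.

For a random seed, the marks are pairwise independent and have a common
probability $\rho$ between $1/(4\Delta)$ and $1/(2\Delta)$. An active node is
therefore selected with probability at least
$\rho-\Delta\rho^2\ge1/(8\Delta)$. We try all seeds, count the selected nodes
for each, and store a best seed. For $V>2400$, Theorem~\ref{thm:many} shows
that it selects at least $V/(9600\Delta)$ nodes.

The network $N_{i+1}$ results from performing the steps of all selected
nodes. Their supports are disjoint, and no edge joins two of them. So no step
changes anything that another step inspects, and the result is the same as if
they were performed one after another. Hence $N_{i+1}$ is equivalent to
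$N_i$, and $\Phi$ drops by $\Omega(V)=\Omega(\Phi)$.

It follows that $T=O(\log n)$. A node of $N_i$ has at most $2^i$ levels.
Thus all levels, names, and seeds are polynomially bounded in $n$.

\subsection{Query Algorithm}

To answer a query about a node $(v,j)$ of $N_{i+1}$, we explore a
neighborhood of $v$ in $N_i$ of constant radius. This reveals the selected
nodes whose steps can affect the answer. We then obtain the answer from the
description of these steps. In total, we make at most $K$ queries to $N_i$,
for an absolute constant $K$, and we keep $O(1)$ words between them.

To decide whether $N_T$ has a route, we store for each of its $O(1)$ nodes
the highest level reached so far. This is initially $1$ at $p$ and $0$
elsewhere. We raise these values along the arcs and wires until nothing
changes. There are $O(2^T)$ increases, and a route exists if and only if $q$
ends with the value $1$.

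\paragraph{Runtime Analysis.}
A query to $N_i$ generates at most $K^i=n^{O(1)}$ queries to $N_0$, so it
takes polynomial time. Counting the nodes of $N_i$, choosing its seed, and
solving $N_T$ need polynomially many queries. The work-space consists of $T$
seeds and a stack of at most $T+1$ frames, each of $O(1)$ words. Hence
reachability can be decided in polynomial time with $O(\log n)$ words.

\paragraph{Reporting a Path.}
Number the edges of $G$, and imagine that edge $i$ has weight $2^i$. Then
lightest paths are unique, and their subpaths are lightest paths. The
heaviest edge on the lightest path from $u$ to $v$ is edge $i$, for the least
$i$ such that $u$ reaches $v$ using only the edges $1,\dots,i$. We find it by
reachability tests in planar subgraphs of $G$. If its tail is not $u$, we
replace $v$ by that tail and repeat. After fewer than $n$ repetitions, we
have the first edge of the path.

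Starting with $u=p$, we find in this way the first edge towards $q$, output
it, and continue from its head. Apart from the tests, this needs $O(1)$
words. This completes the proof of our main result.

\begin{theorem}\label{thm:main}
Let $G$ be a directed planar graph with $n$ vertices, and let $p$ and $q$ be
two of its vertices. We can output a simple directed path from $p$ to $q$, or
report that none exists, in deterministic polynomial time with $O(\log n)$
words of work-space. In particular, directed planar reachability is in
$\mathsf{SC}^2$.\qed
\end{theorem}

\paragraph{Remark.}
Reachability reduces to the planar case with $O(\log n)$ bits for directed
graphs embedded on a fixed surface~\cite{KV}, and for directed graphs without
a $K_5$ minor or without a $K_{3,3}$ minor~\cite{TW}. These problems are
therefore also in $\mathsf{SC}^2$.

\subsection{Geometric Applications}

Let $p$ and $q$ be points in the interior of a polygon with holes, with $p$
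to the left of $q$. The trapezoids of the vertical decomposition can be
recomputed on demand with $O(1)$ words~\cite{ABB}. Direct their adjacency
graph from left to right. This graph is planar. Since trapezoids are convex,
an $x$-monotone path from $p$ to $q$ exists if and only if the trapezoid of
$p$ reaches the trapezoid of $q$. We obtain such a path by joining the
midpoints of the vertical sides that are crossed.

Next, let $a_1,\dots,a_n$ and $b_1,\dots,b_n$ be two sequences of points.
Form the planar graph on the pairs $(i,j)$ with edges from $(i,j)$ to
$(i+1,j)$, $(i,j+1)$, and $(i+1,j+1)$. The discrete Fr\'echet distance is the
least $\delta$ such that there is a path from $(1,1)$ to $(n,n)$ on which all
pairs satisfy $\|a_i-b_j\|\le\delta$. We test each of the $n^2$ candidate
values. Theorem~\ref{thm:main} now gives the following.

\begin{corol}
In deterministic polynomial time and with $O(\log n)$ words of work-space, we
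can find an $x$-monotone path between two interior points of a polygon with
holes and $n$ vertices, if one exists. Within the same bounds, we can compute
the discrete Fr\'echet distance of two sequences of $n$ points.\qed
\end{corol}

\section{Open Problems}

The paths that we report need not be shortest. Can shortest paths in planar
graphs, or in polygons with holes, be found in polynomial time with
polylogarithmic work-space? Our treatment of lenses does not carry over.
Facts (A) and (B) say that certain detours exist, but not that they are
short.

It also remains open whether $O(1)$ words suffice for directed planar
reachability. Our recursion keeps names and levels in each of its
$O(\log n)$ frames, and we do not know how to share them. Finally, the
exponent of the running time depends on the size of the neighborhoods in
Section~\ref{sec:alg} and on the small fraction of nodes selected per round.
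It would be valuable to obtain a small exponent, even with a somewhat larger
polylogarithmic work-space.

\end{document}
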